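\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\be}{\mathbf{1}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\bet}{\beta}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}

\title[Classification of symmetric fusion categories]{On the classification of symmetric fusion categories in positive characteristic}
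\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify symmetric fusion categories in characteristic $p\ge 5$ when $p\le 31$ or $p\equiv 3 \pmod 4$. They are built from pointed categories, Verlinde categories of simple algebraic groups, and one further category in characteristic $29$. For all other primes we prove the same statement up to one undecided type of factor, which would have the numerical invariants of $E_{7\frac12}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\k$ be an algebraically closed field of characteristic $p\ge5$. Let $\Ver_p$ be the Verlinde category, with simple objects $L_1=\be,\dots,L_{p-1}$, and let $\Ver_p^+$ be the subcategory spanned by the $L_s$ with $s$ odd. Ostrik \cite{O} proved that every symmetric fusion category over $\k$ is the category $\Rep(G,\varepsilon)$ attached to a finite group scheme $G$ in $\Ver_p$. He asked which $G$ occur \cite[Question 1.7]{O}. His theorem has since been extended far beyond fusion categories \cite{CEO1,CF}, but the question has remained open.

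The difficulty lies in Lie algebras. A Lie algebra $\g$ in $\Ver_p^+$ is \emph{linearly reductive} if its modules of finite length are semisimple. It then contains a canonical copy of $\fsl_2=L_3$, and the $\g$-modules in $\Ver_p^+$ on which this copy acts canonically form a symmetric fusion category $\C(\g)$.

\begin{example}\label{known}
(i) Let $Q$ be a connected Dynkin diagram with Coxeter number $h<p-1$. Restriction to a principal $SL_2$ turns the Lie algebra of type $Q$ into a simple linearly reductive Lie algebra $\g_{Q,p}$. The category $\C(\g_{Q,p})$ is the Verlinde category of the adjoint group of type $Q$, see \cite{GM} and \cite[Section 4]{EH}.

(ii) Newton \cite{N} found a simple linearly reductive Lie algebra $L_3\oplus L_{15}\oplus L_{27}$ in $\Ver_{29}^+$. It comes from the subregular nilpotent orbit of $E_8$.
\end{example}

A conjecture of Ostrik \cite[Conjecture 4.1]{CEO2} predicted that (i) is a complete list. Newton disproved it by (ii). He also showed that (i) and (ii) are the only examples of length at most three \cite[Theorem 1]{N}, and we use this result. Etingof and Hu \cite{EH} computed the cohomology of all linearly reductive Lie algebras. The root theory of \cite{A+} does not apply to these algebras, since they contain no tori.

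\subsection{}
We say that $\g$ is \emph{of type $E_{7\frac12}$} if it contains neither $L_5$ nor $L_7$ and $\dim\g=190\in\k$. This is the point of Deligne's exceptional series \cite{D} between $E_7$ and $E_8$, see \cite{LM2}. Our main result has no restriction on the length.

\begin{theorem}\label{main}
Let $\g$ be a simple linearly reductive Lie algebra in $\Ver_p^+$. Then either $\g$ is one of the algebras of Example \ref{known}, or $p\ge37$, $p\equiv1\pmod 4$ and $\g$ is of type $E_{7\frac12}$.
\end{theorem}

\begin{corollary}\label{cor}
Assume that $p\le31$ or $p\equiv3\pmod4$. Then every symmetric fusion category over $\k$ is an equivariantization, by a group of order prime to $p$, of a product
$$\mathcal P\boxtimes\C(\g_1)\boxtimes\dots\boxtimes\C(\g_n),$$
where $\mathcal P$ is pointed and the $\g_i$ are as in Example \ref{known}. For the other primes the same holds if factors of type $E_{7\frac12}$ are allowed.
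\end{corollary}

We know no algebra of type $E_{7\frac12}$ with $p\ge37$ and expect that there is none. We have not proved this for $p\equiv 1\pmod 4$, so for those primes the classification falls short by this one case.

\subsection{}
Section \ref{prel} proves a parity rule for the bracket and a criterion for a character of the Grothendieck ring to be the Frobenius--Perron dimension. In Section \ref{jac} the parity rule identifies the algebras containing $L_5$ or $L_7$ as classical. The others lie in Deligne's series, and in Section \ref{exc} semisimplicity restricts their parameter to eleven values. In Section \ref{lift} we lift $\C(\g)$ to a modular category in characteristic zero. Its $S$-matrix provides characters, to which the criterion applies. This determines $\g$ as an object, and Section \ref{proof} determines the bracket.

\section{Preliminaries}\label{prel}

We write identities between morphisms in terms of elements, that is, points over commutative ind-algebras.

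\subsection{Linearly reductive Lie algebras}\label{lr}
Fix $\g$ as in Theorem \ref{main}. We say that $L_{2m+1}$ has \emph{spin} $m$, and we write
$$\g=\bigoplus_m V_m\ot L_{2m+1}=\bigoplus_{i=1}^rL_{2m_i+1},\qquad m_1\le\dots\le m_r\le\tfrac{p-3}2 .$$
The $m_i$ are the \emph{exponents} of $\g$. Spin $c$ occurs in the product of spins $a$ and $b$ exactly when $(a,b,c)$ is \emph{admissible}: it satisfies the triangle inequalities and $a+b+c\le p-2$. We use the following results of \cite{E1,EH}.

(a) A linearly reductive Lie algebra has $V_0=0$, and its subalgebras are linearly reductive.

(b) The homology of the Koszul complex $S\g\ot\wedge\g$ is an exterior algebra on $r$ copies of $\be$. A vector $v\in V_m$ gives a class $\eta_v$ in $S^{p-2m-1}\ot\wedge^{2m+1}$.

(c) The algebra $H^\bullet(\g)=(\wedge\g^*)^\g$ is exterior on generators of degrees $2m_i+1$, and $H^\bullet(\g,X)=H^\bullet(\g)\ot X^\g$. For $v\ne0$, a cycle in $U(\g)\ot\wedge\g$ with leading term $\eta_v$ has nonzero image in $H_{2m+1}(\g)$.

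Since $H^1(\g,\g)=0$, the canonical action of $\fsl_2$ is inner. Put $\C=\C(\g)$. By the PBW theorem and semisimplicity there is an isomorphism of algebras in $\C$
\begin{equation}\label{coend}
S\g^*\simeq U(\g)^*=\bigoplus_{X\text{ simple}}X\ot X^*.
\end{equation}

\subsection{Invariant polynomials}
Let $R=(S\g^*)^\g$ and let $\vartheta$ be the Maurer--Cartan form. The next proof adapts the classical transgression argument.

\begin{proposition}\label{inv}
The Hilbert series of $R$ is
$$R(t)=\prod_{i=1}^r\frac{1-t^{p-m_i}}{1-t^{m_i+1}}.$$
The forms $\Tr_X\vartheta^{2m+1}$, $X\in\C$, generate $H^\bullet(\g)$.
\end{proposition}

\begin{proof}
Let $W$ be the invariant part of the Weil algebra. By (b), $H(W)$ is exterior on classes of degrees $2p-2m_i-1\in[p+2,2p-3]$. By (c), the filtration by polynomial degree has $E_1=R\ot H^\bullet(\g)$.

Let $n\le p-2$ be odd. Suppose that the generators of $H^\bullet(\g)$ of degree less than $n$ lift to elements $\xi_i\in W$ with $d\xi_i\in R$. Let $K=R\ot\wedge(\xi_i)$ be the resulting Koszul complex. The cohomology of the cone of $K\to W$ begins in degree $n$, with the indecomposables of $H^n(\g)$. Hence $H^j(K)=0$ for $0<j\le n$, and these indecomposables are identified with $H^{n+1}(K)$.

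The least total degree in the Koszul homology $H_j(K)$ increases strictly with $j$, as one sees from a minimal resolution of $R$ over the polynomial ring on the $d\xi_i$. Since $n+1$ is even, it follows that $H^{n+1}(K)\subset H_0(K)$. So the generators of degree $n$ lift as well.

In the end $K\to W$ is a quasi-isomorphism. There are no classes of positive even degree below $2p+4$, so the same monotonicity puts the generators of $H(W)$ in $H_1(K)$. The Euler characteristic now gives $R(t)$. By \eqref{coend} the polynomials $\Tr_Xx^{m+1}$ span $R_{m+1}$. They suspend to multiples of $\Tr_X\vartheta^{2m+1}$, which gives the last claim.
\end{proof}

Thus $\dim R_2=\dim V_1>0$. As $\g$ is simple, it has a unique invariant symmetric form up to scale, and $\dim V_1=1$. In particular every subalgebra containing $\fsl_2$ is simple. The structure tensor spans $(\wedge^3\g)^\g$, on which the form is nondegenerate. So the Killing form is nonzero.

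\subsection{Parity}

\begin{proposition}\label{parity}
The component of the bracket from spins $a,b$ to spin $c$ vanishes if $a+b+c$ is even.
\end{proposition}

\begin{proof}
Identify $L=L_{2m+1}$ with the harmonic part of $S^m\fsl_2$. For $X\in\Ver_p$ and $u:L\to X\ot X^*$, let $\tau_X(u)$ be the trace pairing of $u$ with the canonical action of this harmonic part. We claim that if $v\in V_m$ and $\tau_X(v)=0$ for all $X\in\C$, then $v=0$.

Let $\mathfrak f$ be the free Lie algebra on $L$. In weight $p$ its Koszul complex has only the class $\eta$ of $L$. This class therefore lifts to a cycle of $U(\mathfrak f)\ot\wedge\mathfrak f$, and gives a cycle $\gamma\in\wedge^{2m+1}\mathfrak f$ of weight $p$. Every $u$ defines a representation of $\mathfrak f$, and $\langle\Tr_X\vartheta^{2m+1},\gamma\rangle$ is a form of degree $p$ in $u$. Its derivative vanishes, because a variation $\dot\vartheta$ satisfies
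$$\Tr(\dot\vartheta\vartheta^{2m})=\pm\, d\Tr(\dot\vartheta\vartheta^{2m-1}).$$
So this form is $\lambda_X(u)^p$ with $\lambda_X$ linear.

The family $\lambda$ is additive in $X$, invariant under automorphisms of $X$, and satisfies $\lambda_{X\ot L_2}(u\ot1)=2\lambda_X(u)$. Such a family is determined by its value on $L_{m+1}$. Indeed, a nonzero $u$ on $L_n$ induces a nonzero operator on $L_{n+1}\subset L_n\ot L_2$ whenever $L$ occurs in $L_{n+1}\ot L_{n+1}$. The family $\tau$ has the same properties and is nonzero, so $\lambda$ is a multiple of $\tau$.

Thus all the generators in Proposition \ref{inv} vanish on the image of $\gamma$ under $v$. So do their products, since $\mathfrak f$ has no cohomology of degree at least $3$ in weights below $p$. Now (c) gives $v=0$.

The claim says that the top harmonic components of the gradients of $\Tr_Xx^{m+1}$, restricted to $\fsl_2$, span $V_m$. By induction on $m$, every harmonic map $v:\fsl_2\to\g$ with $v\in V_m$ extends to an equivariant polynomial map $\g\to\g$. Two equivariant maps $A,B$ commute pointwise, since $[x,A(x)]=0$ and $[A(x),B(x)]=dB_x([A(x),x])$. Hence $[v(x),v'(x)]=0$ on $\fsl_2$.

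Finally, the product of harmonics of degrees $a$ and $b$ has a nonzero component of each admissible spin $c$ with $a+b+c$ even: Adams' coefficient is a ratio of factorials of integers at most $a+b+c+1<p$.
\end{proof}

\subsection{Characters}
Let $\zeta=e^{2\pi i/p}$ and $S_t=\sum[S^n\g]t^n\in K(\C)[t]$. By (b), $S_t$ divides $(1-t^p)^r$. So for a character $\chi:K(\C)\to\mathbb C$ we have
$$\chi(S_t)=\prod_{j\in\mathbb Z/p}(1-\zeta^jt)^{k_j(\chi)},\qquad k_j=k_{-j}\ge0 .$$
By \eqref{coend}, $f_\chi:=\chi(S_1)=\sum_X|\chi(X)|^2$ is positive, so $k_0=0$. The $k_j$ are therefore determined by $\chi(\g)=-\sum k_j\zeta^j$. For $\chi=\FPdim$ and $0<j<p/2$ we have $k_j=\#\{i:m_i<j\}$. The top coefficient of $S_t$ is invertible, so for every $\chi$
\begin{equation}\label{top}
\Tr_{\mathbb Q(\zeta)/\mathbb Q}\chi(\g)=\sum_jk_j(\chi)=\sum_i(p-1-2m_i).
\end{equation}

\begin{proposition}\label{FP}
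If $k_j(\chi)=0$ for some $j\ne0$, then $\chi$ is Galois conjugate to $\FPdim$. In that case $k_{nj}(\chi)=\#\{i:m_i<n\}$ for $0<n<p/2$.
\end{proposition}

\begin{proof}
We may assume that $j=1$. The orthogonality relations give $R(t)=\sum_\chi\chi(S_t)/f_\chi$. At $t=\zeta$ the term of $\chi$ is, up to a phase independent of $\chi$,
$$\prod_{0<j<p/2}\left(\frac{\cos(2\pi/p)-\cos(2\pi j/p)}{1-\cos(2\pi j/p)}\right)^{k_j(\chi)}.$$
This is nonnegative, and positive exactly when $k_1(\chi)=0$. The term of $\FPdim$ alone is
$$\prod_i\prod_{j=m_i+1}^{p-m_i-1}\frac{1-\zeta^{j+1}}{1-\zeta^j}=R(\zeta).$$
Hence all other terms vanish.
\end{proof}

\section{The Jacobi identity}\label{jac}

\subsection{Racah's equations}
Assume that $\g\ne\fsl_2$. Let $m=m_2$ and $0\neq y\in V_m$. By Proposition \ref{parity}, $y$ acts through maps $T_\delta:V_b\to V_{b+\delta}$ with $|\delta|<m$ and $m+\delta$ odd. To normalize them, realize spin $b$ on polynomials of degree at most $2b$ and use the transvectants $f\ot g\mapsto f^{(m-\delta)}g+\cdots$. Put
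$$\nu(b,\delta)=\binom{2b+m+\delta+1}{m-\delta}\Big/\binom{2b}{m-\delta}.$$
For odd $m$ we choose $y$ so that $\nu(m,0)T_0y=2ay$ for a scalar $a$. This is possible because a quadratic map of $V_m$ to itself has an eigenvector.

Fix $b$ and $b'=b+\sigma$ with $\sigma\ge0$. Define the Racah polynomials by $P_{\sigma-1}=0$, $P_\sigma=1$ and
$$P_{J+1}=\Big(x+\tfrac{J(J+1)}4\Big)P_J-\frac{(J^2-\sigma^2)((2m+1)^2-J^2)((b+b'+1)^2-J^2)}{16(4J^2-1)}P_{J-1}.$$
Put $x_c=\frac14\big(2c(c+1)-b(b+1)-b'(b'+1)-2m(m+1)\big)$. Expand the action of the spin $J$ component of $[y,y]$ in $6j$-symbols. For odd $J$ with $\sigma<J\le m$ we obtain, on $V_b$,
\begin{equation}\label{racah}
\sum_c\nu(c,b'-c)P_J(x_c)\,T_{b'-c}T_{c-b}=
\begin{cases}-\kappa\, b(b+1),&J=1,\\ 0,&1<J<m,\\ -\dfrac{n!\,(2b)!}{2^n(2b-n)!}\,\nu(b,\sigma)\,aT_\sigma,&J=m.\end{cases}
\end{equation}
Here $n=m-\sigma$, and $\kappa$ is a nonzero multiple of $(y,y)$. The $6j$-symbols of $\Ver_p$ are reductions of the classical ones, see \cite[Sections 1, 2]{N}. So \eqref{racah} holds whenever $(m,m,J)$ and $(b,b',J)$ are admissible, with inadmissible maps set to zero. We call it $\mathrm R(b,\sigma,J)$. Invariance of the form gives the adjoint equations.

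When multiplicities are one, put $u_{b,c}=(2b+1)\nu(c,b-c)T_{b-c}T_{c-b}|_{V_b}$. Then $u_{b,c}=u_{c,b}$, and the equations $\mathrm R(b,0,J)$ are linear in these numbers. We write $T_0(b)$ for the scalar $T_0|_{V_b}$.

Let $\g_0$ be the subalgebra generated by $\fsl_2$ and $y$. It is obtained by applying the $T_\delta$ to $V_1$. It is determined by these maps, as its adjoint representation is faithful.

\subsection{Classical types}
The solutions below are the structure constants of Feigin's algebras $\mathfrak{gl}(\lambda)$ and $\fso(\lambda)$ \cite{F}.

\begin{proposition}\label{classical}
If $m=2$, then $\g\simeq\fsl(L_N)$. If $m=3$, then $\g\simeq\fso(L_N)$ or $\g\simeq\fso(L_N\oplus\be)$, with $N$ odd. In all cases $\g$ is as in Example \ref{known}(i).
\end{proposition}

\begin{proof}
Let $m=2$ and take $\kappa=1$. Equation $\mathrm R(2,0,1)$ makes $T_1T_{-1}$ invertible on $V_2$, so $\dim V_2=1$. A lowest vector of $\g_0$ or $\g/\g_0$ generates a chain of consecutive spins, each of multiplicity one, on which
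$$(b-2)u_{b,b+1}-(b+3)u_{b-1,b}=-b(b+1)(2b+1).$$
Hence $u_{b,b+1}=b(b+1)(b+2)\big(1+s((b+1)^2-4)\big)$ for a constant $s$. A chain from $n\ge3$ to $n'$ would give $n'+1\equiv\pm n$, which is impossible. So $\g=\g_0$. The last exponent $n'$ determines $s$, and therefore $\g\simeq\fsl(L_{n'+1})$.

Let $m=3$. Then $\kappa\ne0$, since otherwise $\g_0$ would not be simple. Decompose $\g$ into simple $\g_0$-modules. In each, start from a $T_0$-eigenvector of highest spin. The equations with $\sigma=0$ and the adjoint of $\mathrm R(b,2,3)$ show that the module is a chain of spins $n,n+2,\dots,n'$, each of multiplicity one.

Write $T_0(b)=b(b-1)h_b/(2b+3)$, and put $h_b=0$ if $2b+3=p$. Then $\mathrm R(b,2,3)$ reads
$$(b-1)(b+6)h_b-(b-3)(b+4)h_{b+2}=(2b+3)a .$$
Suppose that the chain contains a pair $b,b+2$ with $b\ge3$. Then $h_b=3(\ell+s)-5sb(b+1)$ along the chain, for constants $\ell,s$. With this $T_0$, the equations with $\sigma=0$ are solved by
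\begin{equation}\label{feigin}
\begin{gathered}
u_{b,b+2}=\frac{15\,b(b+1)(b+2)(b+3)}{2(2b+3)}\big(\ell-s(b+1)^2\big)\big(\ell-s(b+2)^2\big),\\
\kappa=6(\ell-4s)(\ell-9s).
\end{gathered}
\end{equation}
The differences $\Delta$ between the actual values and these satisfy
\begin{gather*}
(2b-3)\Delta u_{b,b+2}-(2b+5)\Delta u_{b-2,b}=-b(b+1)(2b+1)\Delta\kappa,\\
(b-1)(2b-1)(b+6)\Delta u_{b,b+2}=(b+2)(2b+3)(b-5)\Delta u_{b-2,b}.
\end{gather*}
Elimination at $b$ and $b+2$ gives $(b-1)(2b+3)(b+4)\Delta\kappa=0$. So all differences vanish and \eqref{feigin} holds.

At the top of the chain we get $\ell/s=(n'+1)^2$ or $(n'+2)^2$. If $n\ge3$, the bottom gives $\ell/s=(n-1)^2$ or $n^2$, a contradiction. Thus every chain other than $\g_0$ consists of a single spin. Moreover $\g_0\simeq\fso(L_N)$, where $N$ is odd and $N^2=\ell/s$. If $\g_0$ has only the spins $1$ and $3$, the equations with $J=1$ already determine it, and we take $N=p-4$.

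On a remaining summand $L_{N'}$ we have $T_0\ne0$, because $\kappa\ne0$. By \eqref{feigin}, spins $1$ and $3$ generate $\fso(L_{N'})$, so $\g_0\simeq\fso(L_{N'})$. As $N'\ge7$, this forces $N'=N$. The $h_b$ do not all vanish on $\g_0$, so $y\mapsto-y$ is not an automorphism. Hence all these summands are the vector representation, and $\g=\fso(L_N)\oplus (L_N\ot U)$ for a quadratic space $U$.

The module $L_N$ does not occur in its own square. Therefore $[l\ot u,l'\ot u']$ is a fixed nonzero multiple of $(u,u')\,l\wedge l'$. The Jacobi identity for $u,u,u'$ with $u,u'$ orthonormal would fail, so $\dim U\le1$.
\end{proof}

\section{The exceptional series}\label{exc}

In Sections \ref{exc} and \ref{lift} we assume that $\g\ne\fsl_2$ and $V_2=V_3=0$. Then $p\ge11$.

\subsection{Parameters}
Normalize the form so that the Casimir element acts by $6$ on $\g$. Let $\Omega=\sum x_i\ot x^i$ be the split Casimir element. By semisimplicity it is diagonalizable on any tensor product. Put $d=\dim\g\ne0$.

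By Proposition \ref{inv}, $\Tr(\ad x)^4$ is a multiple of $(x,x)^2$. The following consequences are standard \cite{D,Vo}. There are $\al,\bet$ with $\al+\bet=1$ such that $(\Omega+\al)(\Omega+\bet)=0$ on $S^2\g/\be$ and
\begin{equation}\label{square}
\Tr(\ad x_1\cdots\ad x_4)=-\tfrac{\al\bet}2\sum(x_i,x_j)(x_k,x_l)+\text{terms }([x_i,x_j],[x_k,x_l]),
\end{equation}
the sum being over the three pairings. Also $\al\bet(d+2)=-60$, and $\Omega$ vanishes on the kernel $X_2$ of the bracket $\wedge^2\g\to\g$.

If $\Omega$ is scalar on $S^2\g/\be$, the traces of $\Omega$ and $\Omega^2$ give $d=3$, whence $\{\al,\bet\}=\{-3,4\}$. So $\al\ne\bet$ in all cases, and $S^2\g=\be\oplus Y_\al\oplus Y_\bet$.

Let $\bigoplus_kY_k(\al)$ be the quotient of $S\g$ by the ideal generated by $\be\oplus Y_\bet$. We call its points $e$ \emph{$\al$-extremal}. They satisfy $(e,e)=0$ and, as in \cite{CSUW},
\begin{equation}\label{extr}
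\begin{gathered}
{}[e,[e,v]]=\al(e,v)e,\\
[e,[v,[e,w]]]=\tfrac\al2\big(([e,v],w)e-(e,w)[e,v]-(e,v)[e,w]\big).
\end{gathered}
\end{equation}
If $f$ is $\bet$-extremal, then
\begin{equation}\label{ef}
(e,f)^2=0,\qquad(e,f)[e,f]=0,\qquad[e,f]\ot[e,f]=-(e,f)\ad e\ad f,
\end{equation}
where tensors are identified with operators. For the first two identities, compute $([e,f],[e,f])$ and $[f,[e,[e,f]]]$ using the extremality of $e$, and again using that of $f$. For the third, act twice by $f$ on $(\ad e)^2=\al\,e\ot e$, and subtract the identity with the roles of $e$ and $f$ exchanged.

\subsection{Cartan powers}
Write $Y_k=Y_k(\al)$, with $1\le k<p-1$. The Casimir element acts on $Y_k$ by $C=k(6-(k-1)\al)$. Regard $Y_k\ot\g$ as the $\g$-valued functions of $e$ of degree $k$. Define $i:Y_{k-1}\to Y_k\ot\g$ and $j:Y_{k-1}\ot\g\to Y_k\ot\g$ by $i(F)=Fe$ and $j(u)=[e,u]$.

\begin{lemma}\label{six}
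The object $Y_k\ot\g$ has a filtration with six pieces. The upper three are $Y_{k+1}$ and two objects $Z_{k+1}$, $B_{k+1}$. The lower three are quotients of $Y_{k-1}$, $Y_k$ and $Z_k$, where $Z_1=0$. The eigenvalues of $\Omega$ on these pieces are, in this order,
$$-k\al,\quad-\tfrac{k-1}2\al,\quad-\bet,\qquad(k-1)\al-6,\quad-3,\quad\tfrac k2\al-3.$$
\end{lemma}

\begin{proof}
Let $I$ be the sum of the images of $i$ and $j$. Let $B_{k+1}$ be spanned modulo $I$ by the functions $F(e)(e,f)f$, with $f$ a $\bet$-extremal element. The Leibniz rule and \eqref{ef} give $\Omega=-\bet$ on it.

The remaining quotient is dual to the tensors in $Y_k^*\ot\g\subset\g^{\ot k+1}$ whose components in each pair of positions lie in $Y_\al\oplus X_2$. On such a pair $\Omega=-\frac\al2(1+\text{transposition})$. Splitting by symmetry type gives $Y_{k+1}$ and $Z_{k+1}$.

Finally, $j$ kills the functions spanning $B_k$ by \eqref{ef}. It maps the previous $I$ into the image of $i$ by \eqref{extr}. This gives the lower pieces, whose Casimir eigenvalues are already known.
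\end{proof}

The next lemma is a form of the Landsberg--Manivel dimension formula \cite{LM1}. Put
$$N_k(\al)=(6-(2k+1)\al)(6-(k-1)\al)(5-(k-1)\al)(4-k\al).$$

\begin{lemma}\label{ptr}
Suppose that $N_1(\al),\dots,N_k(\al)\ne0$. Then $\bet\ne k\al$, and $Y_{k+1}$ is an orthogonal summand of $Y_k\ot\g$. The partial trace over $\g$ of its projector $\Pi$ is a nonzero scalar.
\end{lemma}

\begin{proof}
We use induction on $k$. By \eqref{square}, the partial traces of $1,\Omega,\dots,\Omega^4$ are
$$d,\quad0,\quad6C,\quad-9C,\quad18C-\tfrac32\al\bet\, C(C-1).$$
Let $\varphi(x)=(x+\frac{k-1}2\al)(x+\bet)(x+6-(k-1)\al)(x+3-\frac k2\al)$. Expanding gives
$$\Tr_\g\varphi(\Omega)=\varphi(-3)+\tfrac34N_k(\al).$$
Since $C\ne0$, the action of $\g$ splits off a copy of $Y_k$, whose projector has partial trace $1$. By Lemma \ref{six} it follows that $\varphi(-k\al)\ne0$ and $\varphi(-k\al)\Tr_\g\Pi=\frac34N_k(\al)$.
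\end{proof}

\subsection{Eleven values}

\begin{proposition}\label{eleven}
After possibly exchanging $\al$ and $\bet$, one of the following holds in $\k$.
$$\begin{array}{c|ccccccccccc}
-\bet/\al&\frac65&\frac54&\frac43&\frac32&\frac53&2&\frac52&3&4&5&6\\[2pt] \hline
d&0&1&3&8&14&28&52&78&133&190&248\\
&&&A_1&A_2&G_2&D_4&F_4&E_6&E_7&E_{7\frac12}&E_8
\end{array}$$
\end{proposition}

\begin{proof}
Let $e,e'$ be $\al$-extremal and $f,f'$ be $\bet$-extremal. For $k,l\ge1$ let $D_0,D_1,D_2$ be the products of $(e,e')^{k-1}(f,f')^{l-1}(e,f')$ with
$$(e,e')(f,f'),\qquad H=([e,f],[e',f']),\qquad(e,f)(e',f')$$
respectively. By \eqref{ef} and \eqref{square}, modulo the annihilator of $(e,f')$ we have
$$H=([e,e'],[f,f']),\qquad H^2=-\tfrac{\al\bet}2(e,e')(f,f')(e,f)(e',f').$$
Let $\Omega$ act on the variables $e,f$, and let $\Omega'$ act on $e,f'$. Put $A=k\al$ and $B=l\bet$. The Leibniz rule, with \eqref{extr} and \eqref{ef}, gives
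\begin{align*}
\Omega D_0&=-BD_0+klD_1,\\
\Omega D_1&=\tfrac12(A-B-5)D_1-\tfrac12(A-1)(B-1)D_2,\\
\Omega D_2&=(A-6)D_2.
\end{align*}
After adding a constant to $\Omega'$, it also gives
\begin{align*}
\Omega'D_0&=-klD_1,\\
\Omega'D_1&=\tfrac{\al\bet}2D_0-\tfrac12(A+B+1)D_1+\tfrac12(A-1)(B-1)D_2,\\
\Omega'D_2&=-D_1-(A+B-1)D_2 .
\end{align*}
The second matrix has eigenvalues $-A$, $-B$ and $-\frac12(A+B-1)$.

Assume that $N_i(\al)\ne0$ for $i\le k$ and $N_i(\bet)\ne0$ for $i\le l$. Contract the $k$ indices of $e'$ with indices of $e$, the $l$ indices of $f$ with indices of $f'$, and the remaining two with each other. By Lemma \ref{ptr}, the results are a common nonzero multiple of those for $k=l=1$. There the projectors onto $Y_\al$ and $Y_\bet$ are linear in $\Omega$ on $S^2\g/\be$, and one finds
\begin{equation}\label{contr}
(D_0,D_1,D_2)\longmapsto-\frac{135(4-\al)(4-\bet)}{\al\bet(\al-\bet)^2}\Big(-\frac{30}{\al\bet},\,-5,\,1\Big).
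\end{equation}
The prefactor is nonzero because $N_1(\al)N_1(\bet)\ne0$.

Take $k=l=5$. The first two diagonal entries of $\Omega$ coincide. Since $\Omega$ is diagonalizable, $D_1=\frac12(5\al-1)(5\bet-1)D_2$. Then \eqref{contr} gives $\al\bet=-6/25$, that is, $d=248$.

Otherwise we may assume that $N_k(\al)=0$ for some $k\le5$. This gives a value in the table, or $\bet/\al\in\{\frac12,\frac14,\frac16,\frac56\}$.

If $\al=n\bet$ with $n=2,4,6$, Lemma \ref{ptr} gives $N_l(\bet)=0$ for some $l\le n$. For $n=2$ this forces $p\in\{11,13,17\}$. For $n=4$ it forces $p\in\{11,17,19,23,29\}$, and for $n=6$ it forces $p\le41$. Each such prime equals $a+nb$ with coprime $a\ne b$ between $1$ and $6$. So we are in the table.

Finally let $(\al,\bet)=(\frac6{11},\frac5{11})$, and take $(k,l)=(4,7)$. Then $B=A+1$, so $-A$ is a double eigenvalue of the second matrix. Hence $(\Omega'+A)(\Omega'+B)D_0=0$. By \eqref{contr}, either $(A-6)(B-6)=0$, or one of the $N_i(\al)$ with $i\le4$ or the $N_i(\bet)$ with $i\le7$ vanishes. This forces $13\le p\le43$ or $p=61$. Each of these primes divides $6a+5b$ for some $a,b$ as above, so again we are in the table.
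\end{proof}

\section{Lifting to characteristic zero}\label{lift}

\subsection{The lifting}
The category $\C$ has global dimension zero, so the lifting theorem used in \cite{O} does not apply. Let $C_X$ be the Casimir eigenvalue of a simple object $X$.

\begin{proposition}\label{lifting}
The category $\C$ lifts to a modular category in characteristic zero. The $C_X$ lie in $\mathbb F_p$, and the twists are $\theta_X=z^{C_X}$ for a primitive $p$th root of unity $z$.
\end{proposition}

\begin{proof}
We deform the associator and the braiding over local Artinian algebras over the Witt ring $W(\k)$. By \eqref{coend}, the endomorphisms of the $n$-fold tensor product functor are the invariant functionals on $(S\g)^{\ot n}$. The linearized pentagon and hexagon equations are thus part of the complex of invariant functionals on the second bar construction \cite{EM} of $S\g$. First order deformations form its group $H^4$. The defects of the pentagon and hexagons form a $5$-cocycle, by the usual coherence identities (compare \cite{BN}). So obstructions lie in $H^5$.

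By \ref{lr}(b), in degrees at most $4$ the algebra $\mathrm{Ext}_{S\g}(\be,\be)$ is $\wedge\g$ together with one class of degree $4$, which comes from $V_1$. In total degrees at most $5$, the spectral sequence of the second bar construction therefore contains only $S^i\g$ in degree $2i$ and this class in degree $5$. So $H^4$ is spanned by the class of $\Omega$, and $\dim H^5\le1$. The versal deformation is thus defined over $W(\k)[[x]]/(F)$ for a single series $F$.

The square of a twist is canonical in a rigid braided category. Here it is congruent to $1$, and its square root congruent to $1$ is a ribbon structure. It satisfies
\begin{equation}\label{twist}
\theta_X\equiv1+xC_X\pmod{(p,x^2)}.
\end{equation}
Over a field, twists are roots of unity by Vafa's theorem, whose proof by determinants \cite{E2} works in every characteristic. Since $C_\g=6$, the deformation cannot exist over $\k[[x]]$. So $p\nmid F$, and Weierstrass preparation gives a lifting over a finite extension of $W(\k)$.

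Its twists have $p$-power order. They are not all trivial, because $\FPdim\g$ is irrational and so the lifting is not symmetric. By \eqref{twist}, $\theta_\g$ has the largest order among them. Every nontrivial fusion subcategory contains $\g$, so the M\"uger center is trivial.

The characters are now $\chi_Y(X)=S_{XY}/d_Y$, where $d_Y$ is the dimension in the lifting, and
\begin{equation}\label{weyl}
d_Y^2=f_{\chi_\be}/f_{\chi_Y}=\prod_{j\ne0}|1-\zeta^j|^{k_j(\chi_\be)-k_j(\chi_Y)} .
\end{equation}
So all $d_Y$ and all $S_{\g Y}$ lie in a multiquadratic extension of $\mathbb Q(\zeta)$. The automorphisms of $\overline{\mathbb Q}$ over this field fix $\chi_\be$ and $\chi_\g$. By Galois symmetry \cite[Theorem II]{DLN}, their squares fix $\theta_\g$. Hence $\theta_\g^p=1$, and \eqref{twist} completes the proof.
\end{proof}

The numbers $|1-\zeta^j|$, $0<j<p/2$, are multiplicatively independent. By \eqref{weyl}, \emph{the numbers $d_\g$ and $d_Y$ determine $\chi_Y(\g)$}.

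\subsection{The dimension of $\g$}
Write $[x]=z^{x/2}-z^{-x/2}$, with exponents taken modulo $p$. The next formula is known under other hypotheses \cite{TW,MST}.

\begin{lemma}\label{qdim}
We have $d_\g=-(z+z^{-1})\dfrac{[6-\al][6-\bet]}{[\al][\bet]}$.
\end{lemma}

\begin{proof}
The braiding $c$ acts on $\be,\g,X_2,Y_\al,Y_\bet$ by $z^{-6},-z^{-3},-1,z^{-\al},z^{-\bet}$. Also $\Tr1=d_\g^2$, $\Tr c^{\pm1}=z^{\pm6}d_\g$ and $\Tr c^2=\Tr c^{-2}$. Compute the trace of
$$c^{-2}(c+1)(c-z^{-\al})(c-z^{-\bet})(c-z)$$
in these two ways. We obtain a quadratic equation for $d_\g$ with leading coefficient $-[\al][\bet][1]$. Its roots are the stated number and $1+\sum_{j=1,4,5}(z^j+z^{-j})$. For the latter, $k_j$ would vanish on two pairs $\pm j$, contrary to Proposition \ref{FP}.
\end{proof}

\subsection{The exponents}

\begin{proposition}\label{exps}
One of the following holds:

(i) $r\le3$;

(ii) $\g$ has the exponents of $\g_{Q,p}$, with $Q$ one of $F_4,E_6,E_7,E_8$;

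(iii) $d=190$, $p\ge37$ and $p\equiv1\pmod4$.
\end{proposition}

\begin{proof}
For small $p$ the columns of Proposition \ref{eleven} overlap. Reducing the values of $d$ modulo $p\le31$, and recalling that $d\ne0$, we see that it suffices to treat $d=1$, the types $Q$ with $p>h+1$, and $d=190$ with $p\ge29$.

\emph{The simply laced types and $d=1$.} For simply laced $Q$, Lemma \ref{qdim} gives $d_\g=\operatorname{rank}Q+\sum q^{\operatorname{ht}\gamma}$, summed over the roots, with $q=z^{\al}$. The coefficients of $1$ and $q$ agree. By Proposition \ref{FP}, $\g$ has the exponents of $\g_{Q,p}$. Our assumptions then exclude $A_1$, $A_2$ and $D_4$. For $d=1$ we get $d_\g=z^2-z+1-z^{-1}+z^{-2}$, and in the same way $\g=L_3\oplus L_{p-2}$.

\emph{Type $F_4$.} Let $\al=-2/3$ and $K=(p-13)/2$. For $1\le k\le K$, the eigenvalues in Lemma \ref{six}, multiplied by $3$, are the distinct residues
$$2k,\quad k-1,\quad-5,\quad-2k-16,\quad-9,\quad-k-9 .$$
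If $Y_{k-1}$ is simple, it therefore occurs at most once in $Y_k\ot\g$. By Frobenius reciprocity, Lemma \ref{ptr} and induction, $Y_1,\dots,Y_K$ are simple.

We claim that $j^*j$ acts on $Z_k$ by a scalar depending only on $k$ and $p$. By induction, the projector of $Y_{k-1}\ot\g$ onto $Y_k$ is a universal combination of $1$, $\Omega$, $\Omega^2$, $ii^*$, $jj^*$ and $j\Omega j^*$. So $j^*j$ is a combination of diagrams on at most three strands, each with at most one cycle, of length at most $5$. These reduce to forests by \eqref{square} and $\Tr(\ad x)^5=0$.

Consider tensors whose components in every pair of positions lie in $Y_\al\oplus X_2$. Between them, a forest on three strands acts by zero or by a polynomial in permutations and the $\Omega$'s. It therefore acts through the group algebra of $S_k$. An element commuting with $S_{k-1}$ is a scalar on $Z_k$, which proves the claim.

Thus the lower pieces of $Y_k\ot\g$ occur exactly as they do for $\g_{F_4,p}$. In the lifting, the dimensions $d_x$ of the eigenspaces $\Omega=x$ satisfy
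$$\sum d_x=d_{Y_k}d_\g,\qquad\sum d_xz^{\pm2x}=d_{Y_k}\chi_{Y_k}(\g).$$
These equations determine the three upper dimensions from the lower ones, since $d_{Y_k}$ determines $\chi_{Y_k}(\g)$. The same recursion, with the same $d_\g$, holds in the category of the quantum group of type $F_4$ at the corresponding root of unity \cite{An}. So $\chi_{Y_K}(\g)$ can be computed there.

Let $\gamma_0$ be the highest root, with $(\gamma_0,\gamma_0)=2$. The answer is $4+\sum_\gamma q^{2(\rho+K\gamma_0,\gamma)}$, with $q$ a primitive $p$th root of unity. Up to sign and modulo $p$, the powers of $q$ for the positive roots are
$$1,1,1,1,\ 2,2,2,\ 3,3,3,\ 4,4,4,\ 5,5,5,\ 6,6,\ 7,7,\ 8,\ 9,\ 10,\ 11.$$
These are the heights of the roots of $F_4$, so Proposition \ref{FP} gives (ii).

\emph{Type $G_2$.} Take $\al=5/2$. The same arguments show that $Y_2$ is simple and has the dimension of the $27$-dimensional module of the quantum group. The highest weight $\lambda$ of that module satisfies $(\lambda+\rho,\gamma)=\operatorname{ht}\gamma$. Proposition \ref{FP} gives $r\le2$.

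\emph{The case $d=190$.} Here $d_\g$ is a Laurent polynomial in $z^{1/4}$ of degree $23$, with constant term $8$ and sum of coefficients $190$. By \eqref{top},
\begin{equation}\label{190}
\sum_i(p-1-2m_i)=8p-190 .
\end{equation}
For $p=29$ this says that $\sum_{i\ge2}(14-m_i)=8$. Since $R(t)$ is a polynomial, the exponents $11$ and $12$ do not occur, and $13$ occurs at most once. Hence $r\le3$.

Now let $p\ge31$ and $p\equiv3\pmod4$. Reducing \eqref{190} modulo $4$, we see that some exponent is even. By Proposition \ref{parity}, the sum $\mathfrak k$ of the components of odd spin is a proper symmetric subalgebra, and it is simple. Its Casimir element acts by $3$ on $\mathfrak k^\perp$ and by some scalar $3+c$ on $\mathfrak k$.

The projector onto $\mathfrak k$ is therefore an eigenvector of $\Omega$ in $S^2\g/\be$, with eigenvalue $-c$. So $c=5/4$ or $c=-1/4$. Taking traces gives $\dim\mathfrak k=3d/(6-c)$, which is $120$ or $456/5$.

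On the other hand, by what we have already proved, $\dim\mathfrak k$ is one of $1$, $3$, $14$, $52$, $78$, $133$, $190$, $248$. For $p\ge31$ these conditions are compatible only when $p=41$, $53$ or $193$. None of these primes is $3$ modulo $4$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Uniqueness of the bracket}

\begin{proposition}\label{unique}
If $r\ge4$ and $\g$ has the exponents of $\g_{Q,p}$, with $Q$ one of $F_4,E_6,E_7,E_8$, then $\g\simeq\g_{Q,p}$.
\end{proposition}

\begin{proof}
Suppose first that $4m_r\le p-2$. Then no negligible morphism enters the Jacobi identity, so $\g$ comes from an ordinary Lie algebra with nondegenerate Killing form. This algebra is classical \cite{S}. Its dimension and its $SL_2$-weights force it to have type $Q$, with the principal $SL_2$.

So we may assume that $p\le43$ for $F_4$ and $E_6$, that $p\le67$ for $E_7$, and that $p\le113$ for $E_8$. Since $r\ge4$, we have $p\ge29,19,29,41$ for $F_4,E_6,E_7,E_8$ respectively. The exponents are those of $Q$, after deleting $(p-1)/2$ and all pairs with sum $p-1$. Take $\kappa=1$. We first show that \eqref{racah} determines all the $u_{b,c}$.

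\emph{Type $E_6$.} Use $\mathrm R(b,0,1)$ for $b=1,11,8,7,5$ in turn, and also $\mathrm R(8,0,3)$ if $p>19$. The one $2\times2$ determinant is $\pm2\cdot3^2\cdot13^2\cdot109$. The only possible cycle of nonzero maps passes through the spins $4,5,8,7$, and $\mathrm R(5,2,3)$ fixes its sign. So the $T_\delta$ are determined. Proposition \ref{exps}, applied to $\g_0$, and its proof show that $\g_0$ has the same exponents as $\g$. This settles type $E_6$.

For the other types we need to know that certain $u_{b,c}$ are nonzero in $\g_{Q,p}$. They are the reductions of the following numbers, obtained by solving the systems below over $\mathbb Q$:
\begin{align*}
F_4:\ &u_{5,7}=\tfrac{2^8\cdot3\cdot19}{13\cdot17},\quad u_{7,11}=\tfrac{2^5\cdot3\cdot7\cdot23}{17\cdot19};\\[3pt]
E_7:\ &u_{5,7}=\tfrac{3\cdot5\cdot7^4}{2^2\cdot13^2},\quad u_{5,9}=\tfrac{3^5\cdot7^4}{2\cdot5^2\cdot13\cdot23},\quad u_{7,11}=\tfrac{3\cdot7\cdot29}{19},\quad u_{9,13}=\tfrac{2^3\cdot3^2\cdot7\cdot17\cdot31}{5\cdot23^2},\\
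&u_{11,13}=\tfrac{2\cdot3^6\cdot7\cdot31}{5^3\cdot23},\quad u_{13,17}=\tfrac{3^2\cdot7^4\cdot17}{2^2\cdot23\cdot31};\\[3pt]
E_8:\ &u_{7,11}=\tfrac{2\cdot17\cdot23\cdot29\cdot41}{5^2\cdot19^2},\quad u_{7,13}=\tfrac{2\cdot3\cdot7\cdot17\cdot23\cdot43}{5^2\cdot19\cdot37},\quad u_{11,17}=\tfrac{3^2\cdot11\cdot17\cdot23\cdot47}{5^2\cdot29\cdot31},\\
&u_{13,19}=\tfrac{3\cdot5^2\cdot7\cdot13\cdot17\cdot29}{31\cdot37^2},\quad u_{17,23}=\tfrac{2\cdot3^2\cdot17\cdot23\cdot29\cdot53}{37^2\cdot41},\quad u_{23,29}=\tfrac{2\cdot17\cdot23\cdot29\cdot59}{3\cdot37\cdot53}.
\end{align*}
Each is a unit modulo $p$ whenever both indices are exponents.

\emph{Type $F_4$.} Use the equations with $\sigma=0$ and $J=1,3$ at $b=11,7,5$ in turn. The determinants involve no prime above $19$.

\emph{Type $E_8$.} Use $\sigma=0$ and $J=1,3,5$, or $J=1,3$ if there are two unknowns, in the following order. The last row gives the part of the determinant prime to $31!$.
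$$\begin{array}{c|cccccc}
b&29&23&19&17&11&13\\
c&29,23&23,19,17&19,17,13&17,13,11&13,11,7&13,7\\ \hline
&37\cdot53&37\cdot41\cdot43\cdot54979&37\cdot269\cdot449&5867&1&1
\end{array}$$
These are units in our range whenever $b$ is an exponent. For $(p,b)=(41,19)$ and $(61,29)$ only $J=1$ is admissible, but there is then only one unknown. Finally $\mathrm R(7,0,1)$ gives $u_{7,7}$.

\emph{Type $E_7$.} Here $u_{5,5}=33a^2/13$. Let $\Delta$ denote differences from $\g_{E_7,p}$. Once the $u_{b,c}$ with $c\ge11$ agree, the equations with $\sigma=0$ and $J=1,3$ at $b=7,9,5$ give
\begin{equation}\label{low}
182\,\Delta u_{5,7}=-17\,\Delta u_{7,9}=56\,\Delta u_{5,9},\qquad15\,\Delta u_{5,5}=15\,\Delta u_{5,9}-2\,\Delta u_{5,7}.
\end{equation}
It therefore suffices to determine $a^2$ and the $u_{b,c}$ with $c\ge11$.

Let $p\ge43$. The equations $\mathrm R(17,0,J)$ give $u_{13,17}$, $T_0(17)^2\ne0$ and $aT_0(17)$, hence $a^2$. Next $\mathrm R(13,4,5)$ gives $T_0(13)$. Then $\mathrm R(13,0,1)$ and $\mathrm R(13,0,3)$ give $u_{11,13}$ and $u_{9,13}$. The two equations $\mathrm R(11,2,J)$ give $T_0(11)$ and $u_{9,11}$. The only primes above $19$ in these two determinants are $419$ and $71$. The equations $\mathrm R(11,0,J)$ then give $u_{7,11}$.

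Let $p=41$. We obtain $a^2$ as before, and the equations $\mathrm R(13,0,J)$ leave one parameter. If $u_{11,13}=0$, they give $T_0(13)^2=28$ and $aT_0(13)=11$, contradicting $a^2=26$. So the equations $\mathrm R(11,2,J)$ give $T_0(11)=-9T_0(13)-2a$. Substituted in the three equations $\mathrm R(11,0,J)$, this gives a nondegenerate linear equation for the parameter. We continue as before.

Let $p=37$. Then $T_0(17)=0$, and $\mathrm R(13,4,5)$ gives $T_0(13)=-6a$. The equations $\mathrm R(13,0,J)$ form an invertible linear system in $a^2$, $u_{11,13}$, $u_{9,13}$. We continue as before.

Let $p=31$. If $u_{9,11}=0$, the equations with $\sigma=0$ give $u_{7,11}=-1$ and $u_{7,9}=13$, contradicting $\mathrm R(9,2,3)$. So the equations $\mathrm R(9,2,J)$ give $T_0(9)=7T_0(11)-9a$. The equations with $\sigma=0$ at $b=11,9$ then express all differences linearly through $\Delta(a^2)$. Those with $J=1,3$ at $b=7,5$ give $\Delta u_{5,5}=3\Delta(a^2)$. As $33/13=24$, we get $\Delta(a^2)=0$.

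Let $p=29$. Then $\mathrm R(13,0,1)$ gives $u_{9,13}$, and $\mathrm R(9,4,5)$ gives $T_0(9)=3a/11$. So $u_{9,9}=16u_{5,5}$. But \eqref{low} and $\mathrm R(9,0,1)$ give $\Delta u_{9,9}=-\Delta u_{5,5}$. Again all differences vanish.

\emph{Signs.} It remains to pass from the $u_{b,c}$ to the $T_\delta$ in types $F_4$, $E_7$, $E_8$. Put $m'=7$ if $m=5$, and $m'=11$ if $m=7$. Choose bases in which the maps $V_m\to V_{m'}$ and $V_c\to V_{c+m-1}$ between exponents equal $1$. They are nonzero by the list above, and they reach every exponent, so $\g=\g_0$.

The numbers $a^2$, $T_0(m')^2$ and $aT_0(m')$ are known, the last by $\mathrm R(m',0,m)$. After replacing $y$ by $\pm y$, both $a$ and $T_0(m')$ are determined. Now proceed by induction on $b=c+m-1$. The equations $\mathrm R(c,\sigma,\sigma+1)$, $\sigma=2,4,\dots,m-1$, give in turn the maps $V_b\to V_{c+\sigma}$, and hence their adjoints. Up to a unit, the coefficient of the unknown is $2m-c(2m-2-\sigma)$. For the maps which occur, it has no prime factor above $13$ if $m=5$, and none above $31$ if $m=7$.
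\end{proof}

\subsection{Completion of the proof}
If $r\le3$, then $\g$ is in Example \ref{known} by \cite[Theorem 1]{N} and the enumeration accompanying it. If $\g$ contains $L_5$ or $L_7$, we apply Proposition \ref{classical}. In all other cases Propositions \ref{exps} and \ref{unique} apply. This proves Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}
Write the category as $\Rep(G,\varepsilon)$, using \cite[Corollary 1.6]{O}. Subgroups of $G$ are linearly reductive, see \cite[Section 3]{CEO2}. By Nagata's theorem $G(\k)$ has order prime to $p$, and the classical part $D$ of the identity component $G^0$ is diagonalizable. After de-equivariantization we may assume that $G(\k)$ is generated by the parity element.

Let $\mathfrak n$ be the sum of the nontrivial isotypic components of $\operatorname{Lie}G$. By \cite{Ve}, the class of $\mathcal O(G)=\bigoplus X\ot X^*$ in $K(\Rep D)\ot K(\Ver_p)$ is a multiple of $[S\mathfrak n^*]$. Every complex character is positive on this class, so no character kills $[S\mathfrak n^*]$.

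If $s$ is even, $[SL_s]$ is killed by a character sending $L_{p-1}$ to $-1$. If $s>1$ is odd, $\sum_n\FPdim(S^nL_s)t^n$ vanishes at a $p$th root of unity. So $[SL_s]$ is also killed by some character if $D$ acts nontrivially on $L_s$. Hence $\mathfrak n\in\Ver_p^+$, and $D$ centralizes $\mathfrak n$.

The adjoint module is semisimple, so $\mathfrak n$ is an ideal complementary to $\operatorname{Lie}D$. By the equivalence with Harish-Chandra pairs \cite{Ve}, $G^0$ is the product of $D$ and the group scheme with distribution algebra $U(\mathfrak n)$. Finally $\mathfrak n$ is a direct sum of simple linearly reductive ideals $\g_i$, and Theorem \ref{main} applies to each. \qed

\end{document}
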